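\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\diag}{diag}

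\begin{document}
\title{Lagrangian lens spaces and symplectic mapping classes of projective threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct Lagrangian spheres and lens spaces in projective threefolds from circle actions whose reduced spaces are K3 surfaces.
The quintic threefold turns out to contain infinitely many pairwise disjoint Lagrangian lens spaces.
Twisting along such Lagrangians, we show that for a smooth hypersurface in $\CP^4$ of degree $5$, or of degree at least $7$, algebraic monodromy has infinite index in the symplectic mapping class group, while symplectomorphisms realize a finite index subgroup of the smooth mapping class group.
On Calabi--Yau hypersurfaces in $(\CP^1)^4$ we find homologically essential Lagrangian spheres which are not vanishing cycles of any K\"ahler degeneration and, for very general K\"ahler classes, infinitely many pairwise disjoint Lagrangian spheres.
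We also give a projective Calabi--Yau threefold with symplectic conifold transitions having $b_3=0$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Tropical Lagrangians and Rigid Curves}

A tropical curve in the base of a Lagrangian torus fibration can often be lifted to a Lagrangian submanifold \cite{Mik19,Mat21,MR20}.
Hicks \cite{Hic20} carries this out for almost toric $4$-manifolds, where an edge is allowed to end on a node if it arrives along the eigenline.
The simplest closed Lagrangian of this kind is the sphere lying over a segment between two nodes.
In a three dimensional base, segments between two strands of the discriminant give lens spaces.

Tropical rational homology spheres are expected to be mirror to rigid rational curves.
Starting from the lines on the quintic, Mak and Ruddat \cite{MR20} found more than $300$ pairwise disjoint ones in a mirror quintic, and so an abelian group of that rank in its symplectic mapping class group.
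Mirror symmetry suggests that there should be many more.
Clemens \cite{Cle83} showed that a Calabi--Yau threefold can contain rigid rational curves of arbitrarily high degree, and contracting disjoint collections of such curves and smoothing gives complex threefolds with $b_2=0$ \cite{Fri91}.
Smith, Thomas and Yau \cite{STY02} introduced the mirror operation on disjoint Lagrangian spheres.
Their examples left undecided whether it leads from a projective Calabi--Yau threefold to a non-K\"ahler one.
Simply connected non-K\"ahler symplectic $6$-manifolds with $c_1=0$ were later built from hyperbolic geometry by Fine and Panov \cite{FP10}.

\subsection{Vanishing Cycles and Monodromy}

Algebraic geometry supplies a projective manifold with Lagrangian spheres, the vanishing cycles of nodal degenerations, and with symplectomorphisms, the monodromies of families.
It is a basic problem to decide whether there are any others.
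Donaldson \cite{Don00} asked if every Lagrangian sphere is a vanishing cycle.
Corti and Smith \cite{CS05} found a counterexample, which is null-homologous and is detected by Mori theory.
The companion question for symplectomorphisms has been studied most closely in real dimension four; see \cite{Sei08,SS20}.

Let $X_d\subset\CP^4$ be a smooth hypersurface of degree $d$, with the Fubini--Study form.
Parallel transport around loops of smooth hypersurfaces defines a subgroup $\Mon_d$ of the symplectic mapping class group:
\[
\Mon_d\subset \pi_0\Symp(X_d)\longrightarrow \pi_0\Diff^+(X_d).
\]
Kreck and Su \cite{KS} computed the group on the right, and Randal-Williams \cite{RW} determined the image of $\Mon_d$ in it.
The image has infinite index when $b_3\neq0$.
The reason is that a diffeomorphism can distort the first Pontryagin class in the sense of Sullivan \cite{Sul77}, while a monodromy cannot; see also \cite{Hai23}.
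To our knowledge, it was not known where the middle group sits between these two.

\subsection{Statement of Main Results}

Our first result says that, up to finite index, all of the diffeomorphisms missed by monodromy are symplectic.

\begin{theorem*}[Restatement of \ref{thm:mcg}]
Let $d=5$ or $d\geq7$.
Then $\Mon_d$ has infinite index in $\pi_0\Symp(X_d)$, and the image of $\pi_0\Symp(X_d)$ has finite index in $\pi_0\Diff^+(X_d)$.
\end{theorem*}

The new symplectomorphisms are twists along Lagrangian lens spaces.
In the quintic these can be made disjoint in infinite numbers.

\begin{theorem*}[Restatement of \ref{thm:packing}, \ref{thm:abelian}]
The quintic threefold contains pairwise disjoint Lagrangians $L_{a,p}\cong L(p,1)$, one for each reduced fraction $a/p\in(0,1)$.
The twists along them generate a free abelian subgroup of infinite rank in $\pi_0\Symp(X_5)$.
\end{theorem*}

In other threefolds the same construction gives spheres.
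Let $W\subset(\CP^1)^4$ be a smooth hypersurface of degree $(2,2,2,2)$, which is a simply connected Calabi--Yau threefold.
Let $\omega_\lambda$ be the restriction of the product form whose factors have areas $\lambda=(\lambda_1,\ldots,\lambda_4)$.

\begin{theorem*}[Restatement of \ref{thm:spheres}, \ref{cor:donaldson}]
If $\lambda=(N+1,N,N,N)$ for a large integer $N$, then $(W,\omega_\lambda)$ contains Lagrangian spheres in all positive odd multiples of a nonzero class in $H_3(W;\ZZ)$.
All but finitely many of these are not vanishing cycles of any nodal K\"ahler degeneration.
If the $\lambda_i$ are linearly independent over $\QQ$, then $(W,\omega_\lambda)$ contains infinitely many pairwise disjoint Lagrangian spheres, no two of which are related by a homeomorphism of $W$.
\end{theorem*}

\begin{theorem*}[Restatement of \ref{thm:conifold}]
There is a simply connected projective Calabi--Yau threefold which, for suitable polarizations, has symplectic conifold transitions with $b_3=0$ and arbitrarily large $b_2$.
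None of these is deformation equivalent to a K\"ahler manifold.
\end{theorem*}

\subsection{Outline of Construction}

Section \ref{sec:background} collects what we need about degenerations, twists and K3 surfaces.

Section \ref{sec:necks} contains the construction.
Suppose that an open subset of a symplectic $6$-manifold carries a free Hamiltonian circle action whose reduced spaces are K3 surfaces.
The area of a class $\alpha$ of square $-2$ is an affine function of the moment map.
At the level where this area vanishes, $\alpha$ is represented by a Lagrangian sphere, whose preimage is a Lagrangian lens space.
Lifting Lagrangians through a reduction is a familiar device \cite{Bir06,AM13}.
What we exploit is that different classes select different levels, so that spheres which would have to intersect in a single K3 surface have disjoint lifts.
Since the K3 lattice is indefinite, the selected levels can be dense.

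In Section \ref{sec:hyper} we find such an open subset in the quintic, by degenerating it to a quintic which is invariant under a circle action.
We then compute how the twist along one of our lens spaces distorts $p_1$.
The answer involves a quadratic form in the weights of the action, which is not constant.
The theorem on mapping class groups follows from this computation and uses no holomorphic curves.

Section \ref{sec:spheres} treats spheres.
For $W$ we use an anticanonical K3 surface in the product of $\CP^1$ with the toric del Pezzo surface of degree six.
For the conifold transitions we use a Kummer surface.

\section{Some Background}
\label{sec:background}

\subsection{Parallel Transport and Twists}

Fubini--Study forms are normalized so that a line has area $1$.
By a \emph{degeneration} we mean a proper holomorphic map $\cX\to\Delta$ to a neighborhood of $[0,1]\subset\CC$, where $\cX$ is an analytic subset of a K\"ahler manifold.
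We require that along each fiber $X_s$ with $0<s\leq1$, the space $\cX$ is smooth and the map is a submersion.
Let $X_0^\circ\subset X_0$ be the open set where these two conditions hold.
The following is standard; compare \cite{HK15}.

\begin{lemma}
\label{lem:transport}
The inclusion of $X_0^\circ$ extends to a smooth family of symplectic embeddings $X_0^\circ\to X_s$, for $s\in[0,1]$.
\end{lemma}
\begin{proof}
Lift $\partial_s$ to the symplectic orthogonal of the fibers.
A trajectory starting in $X_0^\circ$ exists for a short time.
It then continues to $s=1$, because the map is a proper submersion over $(0,1]$.
This flow preserves the fiberwise symplectic forms.
\end{proof}

The same argument shows that $X_d$ and $(W,\omega_\lambda)$ do not depend, up to symplectomorphism, on their defining equations.

Let $L(p,1)$ be the quotient of the unit sphere $S^3\subset\CC^2$ by the $p$-th roots of unity.
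Choose a function $H(r)$ with $H'=2\pi$ near $r=0$ and $H=0$ for $r\geq\epsilon$.
The time one flow of $H(|\xi|)$ on the complement of the zero section of $T^*L(p,1)$ is the identity near the zero section, so it extends to a compactly supported symplectomorphism.
For a Lagrangian $L\subset X$ identified with $L(p,1)$, this defines a \emph{twist} $\tau_L\in\Symp(X)$; see \cite{MW19} for twists along spherical space forms.
Its isotopy class does not depend on $H$ or $\epsilon$.
The lift $\tilde\tau$ of the local model to $T^*S^3$ is the square of the usual Dehn twist.
This has two consequences.
\begin{itemize}
\item By the Picard--Lefschetz formula, a closed $3$-form $\beta$ on $T^*S^3$ satisfies
\begin{equation}
\label{eq:PL}
[\tilde\tau^*\beta-\beta]=\pm2\Big(\int_{S^3}\beta\Big)\PD[S^3]\in H^3_c(T^*S^3;\RR).
\end{equation}
\item The graded lift of $\tau_L$ which is trivial outside a neighborhood of $L$ shifts the grading of $L$ by $\pm4$ \cite[Lemma 5.7]{Sei00}.
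\end{itemize}

\subsection{Lagrangian Spheres in K3 Surfaces}

For a K3 surface $D$ we identify $H_2(D;\ZZ)$ and $H^2(D;\ZZ)$ with the even unimodular lattice $\Lambda$ of signature $(3,19)$.
A \emph{root} is a class of square $-2$.

Fix $\kappa\in\Lambda\otimes\RR$ with $\kappa^2>0$.
The periods orthogonal to $\kappa$ form a domain with two components, which are exchanged by conjugation.
Remove the hyperplanes defined by the roots in $\kappa^\perp$.
By the Torelli theorem and the surjectivity of the period map \cite[Chapter VIII]{BHPV}, what remains parametrizes the marked K3 surfaces on which $\kappa$ is a K\"ahler class.
By Moser's argument, two K\"ahler forms of class $\kappa$ whose periods lie in the same component are related by a symplectomorphism respecting the markings.
We recall a well known consequence, along with a relative version.

\begin{lemma}
\label{lem:k3}
Let $\omega$ be a K\"ahler form on $D$, and let $\alpha$ be a root with $[\omega]\cdot\alpha=0$.
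\begin{enumerate}
\item The class $\alpha$ is represented by an embedded Lagrangian sphere.
\item Let $C\subset D$ be a smooth connected complex curve with $C^2>2$, whose class is a multiple of $[\omega]$.
Then the sphere can be chosen disjoint from $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\kappa=[\omega]$.
Choose a very general real vector $w$ orthogonal to $\kappa$ and $\alpha$ with $w^2=\kappa^2$.
A marked K3 surface with a holomorphic form $\sigma$ of class $\kappa+iw$ has Picard group $\ZZ\alpha$.
By Riemann--Roch and adjunction, it contains a smooth rational curve of class $\pm\alpha$.
This curve is Lagrangian for $\operatorname{Re}\sigma$, which is a K\"ahler form of class $\kappa$ after hyperk\"ahler rotation.
Changing the signs of both $\sigma$ and the marking conjugates the rotated period.
We may therefore assume that this period lies in the same component as that of $D$, which proves the first statement.

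For the second, we use that a nef and big class $[C]$ on a K3 surface is base point free unless the Picard group contains an isotropic class $E$ with $E\cdot C=1$ \cite{SD74}.
Take a very general period orthogonal to $C$ and $\alpha$, in the component of $D$.
The corresponding surface has Picard rank two, and we mark it so that $[C]$ is nef.
If a class $E$ as above existed, the Picard lattice would be a hyperbolic plane, and $C\cdot\alpha=0$ would force $C^2=2$.
So $[C]$ is base point free.
Its multiples contract a single rational curve of class $\pm\alpha$ to a node, and its general member is smooth and misses the node.
Smooth the nodal surface as a polarized surface.
This gives a pair $(D',C')$ together with a Lagrangian vanishing cycle of class $\pm\alpha$ disjoint from $C'$.

Join the periods of $D'$ and $D$ by a path which avoids the complex hypersurfaces where $[C]$ fails to be ample or base point free.
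Singular members of a linear system have real codimension at least two, so we can join $C'$ to $C$ by smooth curves over this path.
Moser's argument carries the sphere to $(D,\omega)$, where it is disjoint from a surface symplectically isotopic to $C$.
An isotopy of closed symplectic submanifolds extends to an ambient symplectic isotopy \cite[Proposition 4]{Aur97}, which finishes the proof.
\end{proof}

\section{Lagrangians from K3 Necks}
\label{sec:necks}

\subsection{Lifting Roots to Lagrangian Submanifolds}

\begin{definition}
A \emph{K3 neck} is a symplectic $6$-manifold $M$ with a free Hamiltonian circle action, whose moment map $\mu:M\to I$ is proper onto an open interval, and whose reduced spaces are a complex K3 surface $D$ with a family of K\"ahler forms $\omega_t$.
\end{definition}

By the Duistermaat--Heckman formula
\[
[\omega_t]=\kappa+te,
\]
where $e\in\Lambda$ is, up to sign, the Euler class of $\mu^{-1}(t)\to D$.
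Taking preimages of cycles gives the \emph{tube map} $T:\Lambda\to H_3(M;\ZZ)$, which does not depend on $t$.
The \emph{level} of a class $\alpha$ with $e\cdot\alpha\neq0$ is
\[
t(\alpha):=-\frac{\kappa\cdot\alpha}{e\cdot\alpha}.
\]

\begin{prop}
\label{prop:lift}
Let $\alpha$ be a root with $p=|e\cdot\alpha|\neq0$ and $t(\alpha)\in I$.
Then $\mu^{-1}(t(\alpha))$ contains an invariant Lagrangian submanifold $L_\alpha$ of class $T(\alpha)$, equivariantly diffeomorphic to $L(p,1)$.
In particular, roots of different levels have disjoint lifts.
\end{prop}
\begin{proof}
By Lemma \ref{lem:k3}, $\alpha$ is represented by a Lagrangian sphere in $(D,\omega_{t(\alpha)})$.
Its preimage in the level set is Lagrangian, and is a principal circle bundle over $S^2$ of Euler number $\pm p$.
\end{proof}

\begin{remark}
Here is the tropical picture, which is not used in any proof.
Suppose that the reduced spaces are almost toric, and consider two nodes with parallel eigenlines.
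As $t$ varies the eigenlines move at constant speeds.
If the speeds differ, there is exactly one value of $t$ at which the nodes can be joined by a tropical segment in the sense of \cite{Hic20}.
In the three dimensional base, this segment joins two skew strands of the discriminant.
\end{remark}

\subsection{Finding Roots}

Let $\Pi\subset\Lambda$ be a primitive sublattice.
A \emph{companion} of $\Pi$ is an isotropic vector $u\in\Pi^\perp$, not in $\Pi\otimes\QQ$, such that $\Pi\oplus\ZZ u$ is primitive.

\begin{lemma}
\label{lem:roots}
If $u$ is a companion of $\Pi$, then every homomorphism $\Pi\to\ZZ$ is given by pairing with a root $\alpha$ such that $u\cdot\alpha=1$.
A companion exists if $\Pi$ has signature $(1,\rho-1)$ with $\rho\leq9$.
\end{lemma}
\begin{proof}
Since $\Lambda$ is unimodular, there is a class $\beta$ which induces the given homomorphism and has $u\cdot\beta=1$.
Take $\alpha=\beta-(\tfrac12\beta^2+1)u$.

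For the second statement, $\Pi^\perp$ is even and indefinite of rank $22-\rho\geq\rho+3$, and its discriminant group is generated by $\rho$ elements.
By \cite[Corollary 1.13.5]{Nik80} it has a hyperbolic plane as an orthogonal summand.
A primitive isotropic vector in this plane is a companion.
\end{proof}

The next lemma moves the level of a root without changing the topology of its lift.

\begin{lemma}
\label{lem:dense}
Let $u\in\Lambda$ be isotropic and orthogonal to $\kappa$ and $e$.
Put $K=\{e,u\}^\perp\subset\Lambda$, and suppose that $\kappa\cdot K$ is dense in $\RR$.
Let $\alpha$ be a root with $e\cdot\alpha\neq0$ and $u\cdot\alpha\neq0$.
For every $m\geq1$ and every nonempty open interval $J$, the roots $\alpha'$ with
\[
\alpha'\equiv\alpha \bmod m\Lambda,\qquad e\cdot\alpha'=e\cdot\alpha,\qquad t(\alpha')\in J
\]
span a subspace of $\Lambda\otimes\QQ$ which contains $K$ and $\alpha$.
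\end{lemma}
\begin{proof}
For $v\in mK$, apply the Eichler transvection
\[
\alpha_v=\alpha+(u\cdot\alpha)v-(v\cdot\alpha)u-\tfrac12v^2(u\cdot\alpha)u .
\]
This is a root which satisfies the first two conditions, and $\kappa\cdot\alpha_v=\kappa\cdot\alpha+(u\cdot\alpha)(\kappa\cdot v)$.
By density, $t(\alpha_{v_0})\in J$ for some $v_0$.
There is also $w\in mK$ with $\kappa\cdot w$ nonzero and as small as we like.
Subtracting multiples of $w$ from a basis and adjoining $w$, we obtain vectors $v_1,\ldots,v_r\in mK$ which span $K\otimes\QQ$ and have $\kappa\cdot v_i$ small.
We may then assume that $t(\alpha_v)\in J$ for all $v=v_0+\sum n_iv_i$ with $n_i\in\{0,1,2\}$.

The map $v\mapsto\alpha_v$ is a polynomial of degree two.
A linear function vanishing on the image of this grid therefore vanishes on $\alpha_v$ for all $v\in K\otimes\QQ$.
Separating the terms of degree two, one and zero, it vanishes on $u$, on $K$ and on $\alpha$.
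\end{proof}

\subsection{Necks in Degenerations}

\begin{lemma}
\label{lem:collar}
Let $D$ be a smooth K3 divisor in a compact K\"ahler threefold $(Y,\omega)$, with normal bundle $\mathcal N$.
For some $\epsilon>0$, a punctured neighborhood of $D$ is a K3 neck over $(0,\epsilon)$ with $\kappa=[\omega|_D]$ and $e=-c_1(\mathcal N)$.
One $\epsilon$ works for any compact smooth family of K\"ahler forms.
If $\alpha$ is restricted from $H^2(Y;\ZZ)$, then $T(\alpha)=0$ in $H_3(Y\setminus D;\ZZ)$.
\end{lemma}
\begin{proof}
Choose a connection form $\theta$ on the circle bundle of $\mathcal N$ with $d\theta=-\nu$, where $\nu$ is a $(1,1)$-form representing $c_1(\mathcal N)$.
By the symplectic neighborhood theorem, which holds with parameters, the form on a punctured neighborhood is $\omega|_D+d(t\theta)$ with $0<t<\epsilon$.
The reduced forms $\omega|_D-t\nu$ are K\"ahler for small $t$.
If $\alpha$ is the intersection of $D$ with a $4$-cycle in $Y$, then $T(\alpha)$ bounds the part of that cycle outside a tubular neighborhood of $D$.
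\end{proof}

If the open set $X_0^\circ$ of a degeneration contains a K3 neck, then so does $X_1$ by Lemma \ref{lem:transport}.
We keep the notation $L_\alpha$ and $T(\alpha)$ for the images in $X_1$.

\begin{lemma}
\label{lem:essential}
Suppose that there are holomorphic $3$-forms $\Omega_s$ on $X_s$ and $\Omega_0$ on $X_0^\circ$, varying continuously, such that $\int_{T(\alpha)}\Omega_0=\int_\alpha\sigma$ for a nonzero holomorphic $2$-form $\sigma$ on $D$ and all $\alpha$.
Then the kernel of $T:\Lambda\to H_3(X_1;\QQ)$ lies in $\Pic(D)$.
Every lift $L_\alpha$ is nonzero in $H_3(X_1;\QQ)$.
\end{lemma}
\begin{proof}
If $T(\alpha)$ is rationally trivial in $X_1$, then it is so in each $X_s$ with $s>0$.
Hence $\int_{T(\alpha)}\Omega_s=0$, and letting $s\to0$ gives $\int_\alpha\sigma=0$.
A root in $\Pic(D)$ is effective up to sign, so it is not orthogonal to any K\"ahler class and has no lift.
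\end{proof}

In the setting of Lemma \ref{lem:collar}, the condition on $\Omega_0$ holds whenever it has a simple pole along $D$, by the residue formula.

\section{Lens Spaces in Hypersurfaces}
\label{sec:hyper}

\subsection{A K3 Neck in the Quintic}

Write the coordinates of $\CP^4$ as $x=(x_0,x_1)$ and $y=(y_0,y_1,y_2)$.
Let $f(x,y)$ be a general polynomial of bidegree $(2,3)$.
It defines both a smooth K3 surface $D\subset\CP^1\times\CP^2$ and a singular quintic in $\CP^4$.
The open subset
\[
M=\{[x:y]\;|\;f(x,y)=0,\ x\neq0,\ y\neq0\}
\]
of this quintic is a $\CC^*$-bundle over $D$, and $df\neq0$ along it.
Rotating $y$ gives a free circle action on $M$, with proper moment map
\[
\mu=\frac{|y|^2}{|x|^2+|y|^2}:M\to(0,1).
\]
The reduction of $\CP^4$ at level $t$ is $\CP^1\times\CP^2$, with the Fubini--Study forms scaled by $1-t$ and $t$.
So $M$ is a K3 neck with
\[
\kappa=h_1,\qquad e=h_2-h_1,
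\]
where the hyperplane classes on $D$ satisfy $h_1^2=0$, $h_1\cdot h_2=3$ and $h_2^2=2$.
They span a primitive sublattice by the Lefschetz hyperplane theorem.
For any integers $0<a<p$, Lemma \ref{lem:roots} gives a root $\alpha$ with
\[
h_1\cdot\alpha=a,\qquad h_2\cdot\alpha=a-p.
\]
It has $e\cdot\alpha=-p$ and level $a/p$.
We denote its lift by $L_{a,p}\cong L(p,1)$.

We place $L_{a,p}$ in $X_d$ in two cases.
\begin{itemize}
\item If $d=5$, we allow all $(a,p)$, and put $g=1$.
\item If $d=5+k$ with $k\geq2$, we require $p=ka$, and let $g$ be a general polynomial of bidegree $(k-1,1)$.
It cuts out a smooth connected curve $C\subset D$ of class $k[\omega_{1/k}]$, with $C^2=6k-4>2$.
By Lemma \ref{lem:k3} we can choose $L_{a,p}$ disjoint from $\{g=0\}$.
\end{itemize}
In both cases consider $F_s=fg+sF$, where $F$ is general of degree $d$.
The hypersurfaces $\{F_s=0\}$ are smooth for $0<s\leq1$, and $dF_0\neq0$ on $M\setminus\{g=0\}$.
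Lemma \ref{lem:transport} carries $L_{a,p}$ to a Lagrangian in $X_d=\{F_1=0\}$.

\begin{claim}
\label{claim:essential}
The class of $L_{a,p}$ in $H_3(X_d;\QQ)$ is nonzero.
\end{claim}
\begin{proof}
Let $\mathrm{vol}$ be the standard section of $K_{\CP^4}(5)$, and let $\Omega_s$ be the residue of $g\,\mathrm{vol}/F_s$.
On $M\setminus\{g=0\}$ the form $\Omega_0$ is the residue of $\mathrm{vol}/f$.
This residue is nowhere zero on $M$.
It is $\CC^*$-invariant, since $f$ and $\mathrm{vol}$ both have weight $3$.
Integrating it over the circle fibers gives a nonzero holomorphic $2$-form $\sigma$ on $D$.
As in Lemma \ref{lem:essential}, the periods of $\Omega_s$ over the transported Lagrangians converge to $\int_\alpha\sigma\neq0$.
\end{proof}

\begin{theorem}
\label{thm:packing}
The quintic $X_5$ contains pairwise disjoint, homologically essential Lagrangians $L_{a,p}\cong L(p,1)$, one for each reduced fraction $a/p\in(0,1)$.
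\end{theorem}
\begin{proof}
These Lagrangians lie in different levels of $\mu$, and all of $M$ embeds in $X_5$.
\end{proof}

\subsection{Commuting Twists}

We distinguish the twists by Seidel's grading argument \cite{Sei00}; compare the treatment of finite families in \cite{MR20}.
This is our only use of Floer theory, and nothing later depends on it.

Let $L$ be a graded spin Lagrangian rational homology sphere in a closed symplectic $6$-manifold with $c_1=0$.
By \cite{FOOO}, the vanishing of $H^2(L;\QQ)$ and $H^1(L;\QQ)$ implies that $L$ has a bounding cochain, unique up to gauge equivalence.
Its $\ZZ$-graded Floer cohomology over the Novikov field has rank one in degrees $0$ and $3$, and vanishes otherwise.
Since Floer cohomology is invariant under graded Hamiltonian isotopy, $L$ is not graded Hamiltonian isotopic to $L[c]$ for any $c\neq0$.

\begin{theorem}
\label{thm:abelian}
The twists along the Lagrangians of Theorem \ref{thm:packing} form a basis of a free abelian subgroup of $\pi_0\Symp(X_5)$.
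\end{theorem}
\begin{proof}
Take distinct members $L_0,L_1,\ldots,L_r$ of the family, with disjoint Weinstein neighborhoods.
Twists supported in these neighborhoods commute.
Suppose that $\phi=\prod_{i\geq1}\tau_{L_i}^{n_i}$ is symplectically isotopic to the identity.
The isotopy is Hamiltonian, as $X_5$ is simply connected.
Give $\phi$ the grading which is trivial away from the neighborhoods of $L_1,\ldots,L_r$.
The isotopy lifts to a graded isotopy from the identity to $\phi[c]$ for some $c$.
Applying it to $L_0$ gives $c=0$.
Applying it to $L_i$ then gives $4n_i=0$.
\end{proof}

\subsection{Distortion of the Pontryagin Class}

Let $h$ be the hyperplane class of $X=X_d$, so that $p_1(X)=\gamma h^2$ with $\gamma=5-d^2$.
We describe Sullivan's distortion as an action on the ways of realizing this identity by forms.
For connections $\nabla,\nabla'$ on a real vector bundle, let $\CS(\nabla,\nabla')$ be the Chern--Simons form, with
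$d\CS(\nabla,\nabla')=p_1(\nabla')-p_1(\nabla)$.

\begin{definition}
Consider triples $(\nabla,\eta,\beta)$, where $\nabla$ is a connection on $TX$, $\eta$ is a closed $2$-form representing $h$, and $\beta$ is a $3$-form with
\[
d\beta=p_1(\nabla)-\gamma\eta^2 .
\]
Two triples are equivalent if they are the ends of such a triple on $X\times[0,1]$.
We write $\mathcal A$ for the set of equivalence classes.
\end{definition}

The pairs $(\nabla,\eta)$ form a convex set.
So if we fix one pair, $\mathcal A$ is the set of possible $\beta$ modulo exact forms, and is an affine space over $H^3(X;\RR)$.
An orientation preserving diffeomorphism fixes $h$, because $b_2=1$ and $h^3\neq0$.
Therefore $\pi_0\Diff^+(X)$ acts on $\mathcal A$ by affine transformations, whose linear parts give the action on $H^3(X;\RR)$.

The equation of $X$ picks out a point of $\mathcal A$.
Split the Euler sequence and the normal sequence using the Fubini--Study metric, to obtain
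\begin{equation}
\label{eq:euler}
\cO\oplus TX\oplus\cO(d)\cong\cO(1)^{\oplus5}.
\end{equation}
Give the line bundles their standard connections and $TX$ any connection $\nabla$.
The Chern--Simons form comparing the two sides is a form $\beta$ with $d\beta=p_1(\nabla)-\gamma\omega^2$.
Let $o\in\mathcal A$ be the class of $(\nabla,\omega,\beta)$.

\begin{claim}
\label{claim:fixed}
The group $\Mon_d$ fixes $o$.
\end{claim}
\begin{proof}
The construction works in families.
Over a loop of nonsingular polynomials, trivialized by parallel transport, it gives a triple on $X\times[0,1]$ joining $o$ to its image under the monodromy.
\end{proof}

To understand the effect of a twist, we restrict \eqref{eq:euler} to a Lagrangian $L\cong L(p,1)$ in the smooth locus of a hypersurface $\{P=0\}$.
The connection on $\cO(1)$ is flat along $L$.
So the universal cover of $L$ has a horizontal lift $z:S^3\to S^9\subset\CC^5$.
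Fix, once and for all, a framing $v_1,v_2,v_3$ of $S^3$ which is invariant under the Hopf action.
The matrix with columns
\[
G=\Big(z,\ dz(v_1),\ dz(v_2),\ dz(v_3),\ \overline{\nabla P(z)}\big/|\nabla P(z)|^2\Big):S^3\to GL(5,\CC)
\]
expresses \eqref{eq:euler} in terms of this framing and of parallel sections of the line bundles.
Here $\nabla P$ is the vector of partial derivatives.
Let $w(L)\in\pi_3GL(5,\CC)=\ZZ$ be the class of $G$.

\begin{lemma}
\label{lem:distortion}
There is a universal constant $c$ with the following property.
If $L\subset X_d$ has $|w(L)|\neq c$, then $\tau_L(o)-o$ is a nonzero multiple of $\PD[L]$.
\end{lemma}
\begin{proof}
Let $U$ be a Weinstein neighborhood supporting $\tau=\tau_L$.
The difference $\tau^*o-o$ is represented by the closed form
\[
\delta(\nabla,\beta)=\tau^*\beta-\beta-\CS(\nabla,\tau^*\nabla),
\]
which has compact support in $U$.
The group $H^3_c(U;\RR)$ is spanned by the dual of $L$.
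It injects into $H^3_c(\tilde U;\RR)$, where $\tilde U\subset T^*S^3$ is the universal cover.
So it suffices to compute on $\tilde U$.

Let $\vartheta$ be the canonical primitive of $\omega$.
Then $\tilde\tau^*\vartheta-\vartheta$ is the differential of a compactly supported function.
Adding $\gamma\,\vartheta\wedge\omega$ to $\beta$ therefore does not change the class of $\delta$.
Neither does replacing $(\nabla,\beta)$ by $(\nabla_0,\beta+\CS(\nabla,\nabla_0))$, since the resulting difference is the differential of a secondary transgression form which vanishes wherever $\tilde\tau$ is locally the identity.
Take for $\nabla_0$ the trivial connection on the tangent bundle of $T^*S^3$ determined by our framing.
Then
\[
\beta_0=\beta+\gamma\,\vartheta\wedge\omega+\CS(\nabla,\nabla_0)
\]
is closed, and
\[
[\delta]=[\tilde\tau^*\beta_0-\beta_0]-[\CS(\nabla_0,\tilde\tau^*\nabla_0)].
\]
The last term depends only on the model $\tilde\tau$, and not on $X$, $L$ or $p$.

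On $S^3$, up to an exact form, $\beta_0$ is the Chern--Simons form of two trivial connections which differ by the gauge transformation $G$.
As $p_1=2\,\mathrm{ch}_2$ for a complex bundle, its integral is $\pm2w(L)$.
By \eqref{eq:PL}, we find $[\delta]=(\pm4w(L)-c')\PD[S^3]$ for a universal constant $c'$.
Take $c=|c'|/4$.
\end{proof}

\begin{lemma}
\label{lem:winding}
We have $w(L_{a,p})=\pm(10a^2-12ap+3p^2)$.
\end{lemma}
\begin{proof}
The matrix $G$ is defined throughout the parallel transport, so we may compute at $s=0$ with $P=fg$.
The Hopf action of $e^{i\theta}$ on $S^3$ covers the rotation of $y$ by $e^{ip\theta}$.
Since $|y|^2=a/p$ along $z$, horizontality gives
\[
z(e^{i\theta}q)=A(\theta)z(q),
\]
where $A(\theta)$ is diagonal with weights $(-a,-a,p-a,p-a,p-a)$.
Under $A$ the polynomial $f$ has weight $b=3p-5a$.
The polynomial $g$ has weight zero: this is clear if $d=5$, and otherwise the weight is $-(k-1)a+(p-a)=0$.
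It follows that
\[
G(e^{i\theta}q)=A(\theta)\,G(q)\,B(\theta)^{-1},\qquad B(\theta)=\diag(1,1,1,1,e^{ib\theta}).
\]
Thus $G$ descends to an isomorphism between the bundles on $\CP^1=S^3/S^1$ associated to $B$ and $A$.
Both extend to $\CP^2$ as sums of line bundles.
Since $\CP^2$ is obtained by attaching a $4$-cell along the Hopf map, their difference class in $K(\CP^2,\CP^1)=\tilde K(S^4)$ has clutching function $G$.
Comparing Chern characters,
\[
\pm w(L_{a,p})=\tfrac12\big(2a^2+3(p-a)^2-(3p-5a)^2\big)=-10a^2+12ap-3p^2. \qedhere
\]
\end{proof}

\subsection{Symplectic Mapping Classes}

We use two results about the smooth manifold $X_d$.
\begin{itemize}
\item The image of $\Mon_d$ in $\Sp(H^3(X_d;\ZZ))$ has finite index \cite{Bea86}.
In particular, it acts irreducibly on $H^3(X_d;\RR)$.
\item The kernel $\mathcal T$ of $\pi_0\Diff^+(X_d)\to\Sp(H^3(X_d;\ZZ))$ has a finite normal subgroup with quotient $H^3(X_d;\ZZ)\cong\ZZ^{b_3}$ \cite{KS}.
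\end{itemize}

\begin{theorem}
\label{thm:mcg}
Let $d=5$ or $d\geq7$.
Then $\Mon_d$ has infinite index in $\pi_0\Symp(X_d)$, and the image of $\pi_0\Symp(X_d)$ has finite index in $\pi_0\Diff^+(X_d)$.
\end{theorem}
\begin{proof}
Put $k=2$ if $d=5$, and $k=d-5$ otherwise.
For each $a\geq1$ we have a Lagrangian $L=L_{a,ka}\subset X_d$, and
\[
|w(L)|=a^2\,|3k^2-12k+10| .
\]
The last factor is nonzero, so we can choose $a$ with $|w(L)|\neq c$.
By Lemma \ref{lem:distortion} and Claim \ref{claim:essential}, $\tau_L(o)=o+v$ with $v\neq0$ proportional to $\PD[L]$.
The twist fixes $L$, so $\tau_L^n(o)=o+nv$.
Thus the orbit of $o$ is infinite.
Its stabilizer contains $\Mon_d$ by Claim \ref{claim:fixed}, which proves the first statement.

Some positive power $\tau_L^n$ acts on $H^3(X_d;\ZZ)$ in the same way as an element $\psi\in\Mon_d$.
Then $\tau_L^n\psi^{-1}$ maps to $\mathcal T$, and acts on $\mathcal A$ as translation by $nv$.
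By irreducibility, the translation vectors of its conjugates under $\Mon_d$ span $H^3(X_d;\RR)$.
The homomorphism $\mathcal T\to H^3(X_d;\RR)$ which records translation vectors factors through $\ZZ^{b_3}$.
Hence the symplectic classes in $\mathcal T$ have an image of rank $b_3$ in $\ZZ^{b_3}$, and so have finite index in $\mathcal T$.
The symplectic classes also have an image of finite index in $\Sp(H^3(X_d;\ZZ))$, and the second statement follows.
\end{proof}

\begin{question}
Does Theorem \ref{thm:mcg} hold for $d=6$?
Our construction misses this degree because the level $1/k=1$ is an end of the neck.
\end{question}

\section{Lagrangian Spheres in Calabi--Yau Threefolds}
\label{sec:spheres}

\subsection{An Example from a Toric del Pezzo Surface}

Let $f_1$ and $f_2$ be general polynomials on $(\CP^1)^4$ of degrees $(0,1,1,1)$ and $(2,1,1,1)$.
The threefold $Y=\{f_1=0\}$ is the product of $\CP^1$ with the toric del Pezzo surface of degree six, and $D=\{f_1=f_2=0\}$ is an anticanonical K3 surface in it.
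For general $F$, the hypersurfaces $\{f_1f_2+sF=0\}$ form a degeneration of $W$ with $Y\setminus D\subset X_0^\circ$.
Let $h_1,\ldots,h_4$ be the classes pulled back from the factors.
By Lemmas \ref{lem:collar} and \ref{lem:transport}, $(W,\omega_\lambda)$ contains a K3 neck over some interval $(0,\epsilon)$, with
\[
\kappa=\textstyle\sum_i\lambda_ih_i,\qquad e=-(2h_1+h_2+h_3+h_4),\qquad T(h_i)=0.
\]
The residue forms of the hypersurfaces converge to a form with a simple pole along $D$, so Lemma \ref{lem:essential} applies.

On $D$ we have $h_i^2=0$, and $h_i\cdot h_j=2$ for $i\neq j$.
The classes $h_2,h_3,h_4$ are the three conic classes of the del Pezzo surface, and extend to a basis of its Picard group.
By the Lefschetz hyperplane theorem for $D\subset Y$, the lattice $\Pi$ spanned by the $h_i$ is primitive.
Let $u$ be a companion of $\Pi$.

The group $H_3(W;\ZZ)$ is free.
The \emph{divisibility} of a nonzero class is the largest integer dividing it.

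\begin{theorem}
\label{thm:spheres}
\begin{enumerate}
\item Let $\lambda=(N+1,N,N,N)$ with $N$ large.
There is a nonzero class $\zeta\in H_3(W;\ZZ)$ such that $m\zeta$ is represented by an embedded Lagrangian sphere for every odd $m\geq1$.
\item Let the $\lambda_i$ be linearly independent over $\QQ$.
Then $(W,\omega_\lambda)$ contains infinitely many pairwise disjoint Lagrangian spheres, whose classes are nonzero and have distinct divisibilities.
\end{enumerate}
In both cases the Lagrangian spheres form infinitely many orbits under $\Symp(W,\omega_\lambda)$.
\end{theorem}
\begin{proof}
The rational class
\[
\xi=\tfrac12(h_1-h_2-h_3+h_4)
\]
pairs with $(h_1,h_2,h_3,h_4)$ as $(-1,1,1,-1)$, and has $\xi^2=-2$.
By Lemma \ref{lem:roots}, there is a root $\alpha_1$ with the same pairings and $u\cdot\alpha_1=1$.
The difference $\alpha_1-\xi$ is orthogonal to $\Pi$, so its square is $\alpha_1^2-\xi^2=0$.
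For odd $m$ put
\[
\alpha_m=\xi+m(\alpha_1-\xi)=m\alpha_1-\tfrac{m-1}{2}(h_1-h_2-h_3+h_4).
\]
The first expression shows that $\alpha_m$ has square $-2$ and pairs with $\Pi$ as $\xi$ does.
The second shows that it is integral, with $T(\alpha_m)=mT(\alpha_1)$.
We have
\[
e\cdot\alpha_m=1,\qquad u\cdot\alpha_m=m,\qquad t(\alpha_m)=\lambda_1-\lambda_2-\lambda_3+\lambda_4 .
\]

For the first statement, rescale $\lambda$ to $(1+\frac1N,1,1,1)$.
These forms lie in a compact family, so $\epsilon$ is independent of $N$.
Once $1/N<\epsilon$, every $\alpha_m$ lifts to a Lagrangian sphere by Proposition \ref{prop:lift}.
The class $\zeta=T(\alpha_1)$ is nonzero by Lemma \ref{lem:essential}.

For the second, note that $\Pi\oplus\ZZ u$ is primitive.
So $K=\{e,u\}^\perp$ contains classes pairing with the $h_i$ as $(0,1,-1,0)$ and $(0,0,1,-1)$, and $\kappa\cdot K$ is dense.
Choose disjoint open intervals $J_m\subset(0,\epsilon)$.
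Lemma \ref{lem:dense} gives roots $\alpha_m'\equiv\alpha_m\bmod m\Lambda$ with $e\cdot\alpha'_m=1$ and level in $J_m$.
Their lifts are pairwise disjoint spheres.
The class of the $m$-th sphere is nonzero and divisible by $m$, so a subsequence has distinct divisibilities.
Finally, divisibility is preserved by homeomorphisms.
\end{proof}

\subsection{Comparison with Vanishing Cycles}

A \emph{nodal K\"ahler degeneration} is a proper holomorphic map from a K\"ahler manifold $\cX$ to a disk, whose critical points are nondegenerate and lie over $0$.
We call a Lagrangian sphere in $(X,\omega)$ a \emph{vanishing cycle} if some symplectomorphism from $X$ to a smooth fiber of some such degeneration takes it to the vanishing cycle of a critical point.
No condition is put on the complex structure of this fiber.

\begin{prop}
\label{prop:bounded}
If $\lambda$ is integral, then the nonzero homology classes of vanishing cycles in $(W,\omega_\lambda)$ have bounded divisibility.
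\end{prop}
\begin{proof}
Let $\cX$ be a nodal K\"ahler degeneration with smooth fiber symplectomorphic to $W$.
Up to homotopy $\cX$ is obtained from $W$ by attaching $4$-cells, so $H^2(\cX;\ZZ)\cong H^2(W;\ZZ)$.
Thus $c_1(\cX)=0$, and the K\"ahler class is the first Chern class of a positive line bundle $\mathcal L$.
The central fiber is a projective threefold with terminal singularities and numerically trivial canonical class.
By Koll\'ar's effective results \cite[Theorem 1.1, Lemma 1.2]{Kol93}, there is a universal $n$ such that the $n$-th power of any ample line bundle on such a threefold is very ample.
Its higher cohomology is zero by Kawamata--Viehweg vanishing, so its sections extend to the nearby fibers.
Hence $\mathcal L^n$ embeds the fibers near $0$ in a projective space $\CP^r$.
Both $r$ and the Hilbert polynomial are determined by $(W,\omega_\lambda)$ through Riemann--Roch.

Consider the pairs $(Z,Z\cap B)$, where $Z$ ranges over this Hilbert scheme and $B$ over the closed balls in $\CP^r$.
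They form a semialgebraic family, so they have finitely many homeomorphism types by Hardt's triviality theorem \cite{Har80}.
For a small ball $B$ around a node and a nearby smooth fiber $Z$, the vanishing cycle generates the image of $H_3(Z\cap B;\ZZ)\to H_3(Z;\ZZ)$.
So only finitely many divisibilities occur.
\end{proof}

\begin{corollary}
\label{cor:donaldson}
For a large integer $N$, all but finitely many of the spheres in the first part of Theorem \ref{thm:spheres} are not vanishing cycles, and are not even homologous to vanishing cycles. \qed
\end{corollary}

\begin{question}
Can a closed symplectic manifold with integral symplectic class contain infinitely many pairwise disjoint Lagrangian spheres?
\end{question}

\subsection{Conifold Transitions}

We recall a result of Smith, Thomas and Yau \cite[Section 2]{STY02}.
Let $L_1,\ldots,L_n$ be disjoint Lagrangian spheres in a closed symplectic $6$-manifold, and suppose that $\sum a_i[L_i]=0$ with every $a_i\neq0$.
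Then one of the conifold transitions in these spheres is symplectic.
It is simply connected with $c_1=0$ if the original manifold is.
If the spheres span a subspace of dimension $r$, the transition lowers $b_3$ by $2r$ and raises $b_2$ by $n-r$.

Let $D$ be the Kummer surface of a product of two non-isogenous elliptic curves.
It has Picard rank $18$, and its transcendental lattice $U(2)^{\oplus2}$ contains a primitive isotropic vector $u$.
Negation on one factor induces an involution $\iota$ of $D$, which fixes eight disjoint smooth rational curves $C_1,\ldots,C_8$.
The quotient $Q=D/\iota$ is the blowup of $\CP^1\times\CP^1$ in $16$ points.
For an elliptic curve $E$, let $V$ be the blowup of $(D\times E)/(\iota,-1)$ along its singular locus.
This is Borcea's simply connected Calabi--Yau threefold, with $b_2=51$ and $b_3=8$ \cite{Bor97}.

\begin{claim}
\label{claim:borcea}
For a suitable $E$ and K\"ahler form, $V$ contains a K3 neck over $D$ with $e=-[C_1]$, to which Lemma \ref{lem:essential} applies, and for which $\kappa\cdot u=0$ and $\kappa\cdot\{e,u\}^\perp$ is dense.
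\end{claim}
\begin{proof}
Let $\mathcal E\to\Delta$ be the Legendre family near a fiber $B_1\cup B_2$ of type $I_2$.
Negation fixes four disjoint sections, and exchanges the two nodes.
We number the sections so that the first two meet $B_1$ and the last two meet $B_2$.
Let $\cX$ be the blowup of $(D\times\mathcal E)/(\iota,-1)$ along its singular locus, with exceptional divisors $G_{ij}$ for $1\leq i\leq8$ and $1\leq j\leq4$.
It is smooth, and its central fiber has two components $Y_1,Y_2$.
They meet along a copy of $D$, which has trivial normal bundle in each.

Each component is a conic bundle over $Q$.
The fiber over a point of $C_i$ is a chain $\ell'+2\ell+\ell''$, in which $\ell'$ and $\ell''$ are exceptional curves of the blowup and $\ell$ meets $D$ once.
Let $R\subset Y_1$ be the ruled surface swept out by the curves $\ell$ over $C_1$.
Its normal bundle in $\cX$ restricts to $\cO(-1)^{\oplus2}$ on each ruling, so we can flop it.
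This gives a smooth total space $\cX^+$ over $Q\times\Delta$, with the same smooth fibers.
On the central fiber, the flop contracts $R$ to $C_1\subset D$ and blows up $C_1$ in $Y_2$.
So the normal bundle of $D$ in $Y_1^+$ is $\cO(C_1)$.

We check that $\cX^+$ is projective over a smaller disk.
Let $P$ be the pullback of the anticanonical class of the smooth surface $\mathcal E/\pm1$.
It has degree $1$ on each curve $\ell$, degree $0$ on $\ell'$ and $\ell''$, and degree $2$ on the smooth conics.
A divisor $G_{ij}$ has degree $-2$ on its own exceptional curves, and degree $1$ on the adjacent $\ell$.
Consider
\[
5P-\textstyle\sum_{i,j}G_{ij}-2G_{11}-2G_{12}.
\]
It has degree $-1$ on the rulings of $R$, and degrees $6,6,3$ on the three curves of a fiber over $Q$ which meet such a ruling.
It is positive on all other curves in the fibers over $Q$.
After the flop, the four degrees just listed become $1,5,5,2$.
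Its transform is therefore ample on the central fiber after adding a sufficiently ample class from $Q$.

Now take a K\"ahler form on $\cX^+$ from a projective embedding, and add the pullback of a K\"ahler form of very general class on $Q$.
Apply Lemma \ref{lem:collar} to $D\subset Y_1^+$, and then Lemma \ref{lem:transport}.
The class $\kappa$ lies in $\Pic(D)\otimes\RR$, so it is orthogonal to $u$.
Among the classes pulled back from $Q$, only the multiples of $e$ vanish on $\{e,u\}^\perp$, which gives the density.
Finally, the product of the holomorphic form of $D$ with the relative differential of $\mathcal E$ descends to the family, and has a simple pole along $D\subset Y_1^+$.
\end{proof}

\begin{theorem}
\label{thm:conifold}
For every $n\geq8$ there is an integral K\"ahler form on $V$, and a symplectic conifold transition of $V$ in $n$ Lagrangian spheres which is simply connected and has
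\[
c_1=0,\qquad b_2=47+n,\qquad b_3=0.
\]
This transition is not deformation equivalent to a K\"ahler manifold.
\end{theorem}
\begin{proof}
The vector $u$ is a companion of $\ZZ e$.
Indeed, if $qe+q'u\in\Lambda$ with $q,q'$ rational, then its square $-2q^2$ is even, so $q$ and then $q'$ are integers.
Lemma \ref{lem:roots} gives a root $\alpha$ with $e\cdot\alpha=u\cdot\alpha=1$.
Since $e^2\neq0$, the lattice $K=\{e,u\}^\perp$ together with $e$ and $\alpha$ spans $\Lambda\otimes\QQ$.
By Lemma \ref{lem:dense}, the roots with $e\cdot\alpha'=1$ and level in any given open interval therefore span $(\Lambda/\Pic(D))\otimes\QQ$, which has dimension $4$.

Choose $n$ such roots successively, with levels in disjoint subintervals of the neck.
We arrange that the first four, and also the next four, are bases of this quotient.
Their lifts are disjoint Lagrangian spheres.
By Lemma \ref{lem:essential}, each of the two quadruples is linearly independent in $H_3(V;\QQ)$.
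Disjoint spheres span an isotropic subspace and $b_3=8$, so the span has dimension exactly $4$.
Each class is thus in the span of the others, and a general relation among them has no zero coefficient.

Since $H^2(S^3;\RR)=0$, these finitely many spheres persist under a small change of the K\"ahler form.
As $h^{2,0}(V)=0$, we can make its class rational, and then integral by scaling.
The result of \cite{STY02} now gives the transition and its Betti numbers.
A simply connected compact K\"ahler threefold with $c_1=0$ has a holomorphic volume form, so it has $b_3\geq2$.
\end{proof}

\begin{thebibliography}{BHPV04}
\small
\bibitem[AM13]{AM13} M. Abreu and L. Macarini. Remarks on Lagrangian intersections in toric manifolds. \emph{Trans. Amer. Math. Soc.} 365 (2013).
\bibitem[Aur97]{Aur97} D. Auroux. Asymptotically holomorphic families of symplectic submanifolds. \emph{Geom. Funct. Anal.} 7 (1997).
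\bibitem[BHPV04]{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven. \emph{Compact complex surfaces}. Second edition, Springer, 2004.
\bibitem[Bea86]{Bea86} A. Beauville. Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes. \emph{Lecture Notes in Math.} 1194, Springer, 1986.
\bibitem[Bir06]{Bir06} P. Biran. Lagrangian non-intersections. \emph{Geom. Funct. Anal.} 16 (2006).
\bibitem[Bor97]{Bor97} C. Borcea. K3 surfaces with involution and mirror pairs of Calabi--Yau manifolds. \emph{Mirror symmetry II}, Amer. Math. Soc., 1997.
\bibitem[Cle83]{Cle83} H. Clemens. Homological equivalence, modulo algebraic equivalence, is not finitely generated. \emph{Publ. Math. IH\'ES} 58 (1983).
\bibitem[CS05]{CS05} A. Corti and I. Smith. Conifold transitions and Mori theory. \emph{Math. Res. Lett.} 12 (2005).
\bibitem[Don00]{Don00} S. Donaldson. Polynomials, vanishing cycles and Floer homology. \emph{Mathematics: frontiers and perspectives}, Amer. Math. Soc., 2000.
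\bibitem[FP10]{FP10} J. Fine and D. Panov. Hyperbolic geometry and non-K\"ahler manifolds with trivial canonical bundle. \emph{Geom. Topol.} 14 (2010).
\bibitem[Fri91]{Fri91} R. Friedman. On threefolds with trivial canonical bundle. \emph{Proc. Sympos. Pure Math.} 53, Amer. Math. Soc., 1991.
\bibitem[FOOO09]{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono. \emph{Lagrangian intersection Floer theory: anomaly and obstruction}. Amer. Math. Soc., 2009.
\bibitem[Hai23]{Hai23} R. Hain. Mapping class groups of simply connected K\"ahler manifolds. arXiv preprint, 2023.
\bibitem[HK15]{HK15} M. Harada and K. Kaveh. Integrable systems, toric degenerations and Okounkov bodies. \emph{Invent. Math.} 202 (2015).
\bibitem[Har80]{Har80} R. Hardt. Semi-algebraic local-triviality in semi-algebraic mappings. \emph{Amer. J. Math.} 102 (1980).
\bibitem[Hic20]{Hic20} J. Hicks. Tropical Lagrangians in toric del-Pezzo surfaces. arXiv:2008.07197.
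\bibitem[Kol93]{Kol93} J. Koll\'ar. Effective base point freeness. \emph{Math. Ann.} 296 (1993).
\bibitem[KS19]{KS} M. Kreck and Y. Su. Mapping class group of manifolds which look like the product of two spheres. \emph{Amer. J. Math.}; first posted on arXiv in 2019.
\bibitem[MR20]{MR20} C. Y. Mak and H. Ruddat. Tropically constructed Lagrangians in mirror quintic threefolds. \emph{Forum Math. Sigma} 8 (2020).
\bibitem[MW19]{MW19} C. Y. Mak and W. Wu. Dehn twists and Lagrangian spherical manifolds. \emph{Selecta Math.} 25 (2019).
\bibitem[Mat21]{Mat21} D. Matessi. Lagrangian pairs of pants. \emph{Int. Math. Res. Not.} (2021).
\bibitem[Mik19]{Mik19} G. Mikhalkin. Examples of tropical-to-Lagrangian correspondence. \emph{Eur. J. Math.} 5 (2019).
\bibitem[Nik80]{Nik80} V. Nikulin. Integral symmetric bilinear forms and some of their applications. \emph{Math. USSR Izv.} 14 (1980).
\bibitem[RW23]{RW} O. Randal-Williams. Monodromy and mapping class groups of 3-dimensional hypersurfaces. \emph{Math. Ann.}; first posted on arXiv in 2023.
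\bibitem[SD74]{SD74} B. Saint-Donat. Projective models of K-3 surfaces. \emph{Amer. J. Math.} 96 (1974).
\bibitem[Sei00]{Sei00} P. Seidel. Graded Lagrangian submanifolds. \emph{Bull. Soc. Math. France} 128 (2000).
\bibitem[Sei08]{Sei08} P. Seidel. Lectures on four-dimensional Dehn twists. \emph{Lecture Notes in Math.} 1938, Springer, 2008.
\bibitem[SS20]{SS20} N. Sheridan and I. Smith. Symplectic topology of K3 surfaces via mirror symmetry. \emph{J. Amer. Math. Soc.} 33 (2020).
\bibitem[STY02]{STY02} I. Smith, R. Thomas and S.-T. Yau. Symplectic conifold transitions. \emph{J. Differential Geom.} 62 (2002).
\bibitem[Sul77]{Sul77} D. Sullivan. Infinitesimal computations in topology. \emph{Publ. Math. IH\'ES} 47 (1977).
\end{thebibliography}
\end{document}
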